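\documentclass[10pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\Sh}{\mathbb S}
\newcommand{\sS}{\mathsf S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fS}{\mathfrak S}
\newcommand{\om}{\overline{\mathcal M}}
\newcommand{\one}{\mathbf 1}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
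\newcommand{\lla}{\langle\!\langle}
\newcommand{\rra}{\rangle\!\rangle}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\tw}{\mathrm{tw}}
\newcommand{\rot}{\mathrm{rot}}
\DeclareMathOperator{\Hol}{Hol}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Nov}{Nov}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\ev}{ev}
\newcommand{\pf}{\noindent{\bf Proof. }}
\newcommand{\epf}{ q.e.d.\medskip}
\newcommand{\Part}[1]{\bigskip\begin{center}{\bf #1}\end{center}}

\begin{document}

\title[Virtual localization to the fixed locus]{Symplectic virtual localization to the fixed locus and the Virasoro constraints}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For any Hamiltonian torus action on a closed symplectic manifold, we sum the virtual localization formula in closed form in all genera. We deduce that the manifold satisfies the Virasoro constraints if and only if its fixed components do.
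\end{abstract}

\maketitle

Let a torus $T$ act on a closed symplectic manifold $(X,\omega)$, with fixed locus $F=\coprod F_i$. Following Kontsevich (\cite{K1}), one computes the Gromov-Witten invariants of $X$ by localizing on the moduli spaces of stable maps. The virtual localization formula is due to Graber-Pandharipande (\cite{GP}) for projective varieties and to Chen-Li (\cite{CL}) for symplectic circle actions. Hirschi (\cite{H}) proved it for Hamiltonian torus actions with global Kuranishi charts. Cai (\cite{Ca}) developed its genus zero consequences, and Yan (\cite{Y}) gave a $K(n)$-local version.

These formulae end in integrals over fixed loci in the moduli spaces, which contain families of broken gradient spheres. One would prefer a formula in terms of $F$. For projective varieties there is a reduction procedure of Musta\c{t}\u{a}-Musta\c{t}\u{a} (\cite{MM}). Closed formulae are known for isolated fixed points (\cite{G1}), for toric bundles (\cite{CGT}) and for the scaling action on $\PP(V\oplus\cO)$ (\cite{OA}). They have poles where the equivariant parameter vanishes. As Givental remarks in \cite{G1}, it is then unclear what they say about the ordinary invariants. The purpose of this paper is to treat both problems for arbitrary Hamiltonian actions. We prove the following, for symplectic manifolds and for projective varieties.
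\begin{itemize}
\item In all genera, the equivariant Gromov-Witten classes of $X$ are a sum over stable graphs of the twisted classes of $F$. Everything else in the sum is read off from the genus zero two-point invariants (Theorem \ref{thm_loc}).
\item The ordinary theory of $X$ satisfies the Virasoro constraints if and only if that of every $F_i$ does (Theorem \ref{thm_iff}). For a circle action, it suffices to know them for those $F_i$ whose normal weights have nonnegative sum (Theorem \ref{thm_half}).
\end{itemize}
Consequently the constraints hold for every Hamiltonian action with isolated fixed points. They hold for a blow-up if and only if they hold for the manifold and the centre, and they are a birational invariant of smooth projective threefolds. Transfer theorems of this kind were known for toric bundles (\cite{CGT}) and, from base to total space, for projective bundles (\cite{OA}).

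The proofs have three ingredients. (1) A cutting formula for localized virtual classes. With it we follow the scheme of \cite{G1} and \cite{CGT} without describing any space of gradient spheres. (2) Iritani's shift operator (\cite{I1}). The device of subtracting its logarithm from the grading operator, and of moving constraints between the branches of its spectrum, is from \cite{OA}, the work closest to ours. There the spectrum is an explicit connected curve. (3) Galois theory over a Tate algebra, which replaces that explicit curve and gives access to the non-equivariant limit. Non-archimedean spectral decompositions were used in this subject in \cite{KKPY}.

Two limitations should be stated. The formula of \cite{CL} also allows non-Hamiltonian actions, which we do not treat, because our charts need an equivariant polarization. Also, we do not prove the Virasoro conjecture for an arbitrary variety.

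Part I collects the facts we need on virtual classes and on Givental's formalism. Part II proves the localization formula and constructs the shift operator. Part III studies the non-equivariant limit. Part IV proves the theorems on the Virasoro constraints and ends with applications.

\Part{Part I. Preliminary}

We work in either of two settings.
\begin{itemize}
\item[(S)] $X$ is a closed connected symplectic manifold with a Hamiltonian torus action. Virtual classes are defined by global Kuranishi charts.
\item[(P)] $X$ is a smooth connected projective variety with an algebraic torus action, and $\omega$ is an ample class. Virtual classes are the algebraic ones.
\end{itemize}
Cohomology has complex coefficients. Odd classes are allowed, with the usual signs.

\section{Virtual classes}\label{sec_vir}

We prove Propositions \ref{prop_ax} and \ref{prop_cut} in (S). In (P), Proposition \ref{prop_ax} is in \cite{B} and \cite{CG}, and Proposition \ref{prop_cut}(1) is the theorem of \cite{GP}. The rest follows there by taking fixed and moving parts of the normalization sequence, as in \cite[\S4]{GP}. From \S\ref{sec_giv} on, the proofs are the same in both settings.

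\subsection{Charts over a family of curves}\label{sec_chart}
Let a torus $K$ act in a Hamiltonian way on a closed symplectic manifold $Y$, preserving a compatible $J$. Fix a class $\beta$. Let $\mathcal C\to B$ be a holomorphic family of marked prestable curves over a complex manifold, acted on by a compact connected group $G$. Let $\Hol(B)$ be the space of pairs $(b,u)$, where $u:C_b\to Y$ is a stable $J$-holomorphic map of class $\beta$.

Let $W\subset \Hol(B)$ be open, relatively compact and $G\times K$-invariant. By the Peter-Weyl theorem there is a finite dimensional invariant space $O$ of sections of $\Omega^{0,1}_{\mathcal C/B}\otimes TY$ over $\mathcal C\times Y$ which maps onto the cokernel of the linearized operator $D_u$ at every point of $\overline W$. The supports avoid the nodes and may be taken to avoid the markings.

We use the gluing theorem of \cite{Sw}, as applied in \cite{HS} and \cite{AMS}. It says that near $W$ the solutions $(b,u,o)$ of
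$$\bar\partial_Ju+o(\cdot,u)=0$$
form a rel-$C^\infty$ manifold $\cT$ over $B$. That is, $\cT$ is locally the product of $B$ and a Euclidean space, with transition maps that are smooth along the fibres. Its vertical tangent bundle satisfies $T_{\cT/B}-O=\ind D_u$, and we orient it by deforming $D_u$ to its complex linear part.

Since $W=\{o=0\}$, the Thom class of $O$ defines an equivariant Borel-Moore class $[W]$. If $O\subset O'$, then $\cT$ is cut out of $\cT'$ transversally along the fibres. Hence $[W]$ does not depend on $O$. It is compatible with shrinking $W$. It is also compatible with Gysin pull-back along a map $B'\to B$, because $\cT$ pulls back to $\cT\times_BB'$.

If a finite cover $\tilde K$ of $K$ acts on the fibres of $\mathcal C\to B$, the same construction applies to equivariant maps. One replaces $\cT$ and $O$ by their fixed parts.

\subsection{Descent}
Let $\fS$ be a smooth Artin stack carrying a family of curves, and let $M$ be a compact open part of $\Hol(\fS)$. A \emph{cover} is a smooth morphism $B\to\fS$, with an action over $\fS$ of a group $G$ whose stabilizers act faithfully on the curves. Over $M$, the map $\Hol(B)/G\to M$ is a submersion with oriented fibres, so homology classes of $M$ pull back. A \emph{presentation} is a cover together with a $K$-invariant section $\sigma$ of this map.

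The stack $\fM=\fM_{g,n}$ of prestable curves has a presentation (\cite{HS}). Since the action is Hamiltonian, $Y$ has an equivariant line bundle $L$ with an invariant connection whose curvature tames $J$. For large $p$, the bundles $L_u=(\omega_C^{\log}\otimes u^*L^3)^p$ are very ample and have no $H^1$. Let $B$ parametrize marked curves embedded in $\PP^r$ by a complete linear system of this degree with no $H^1$, and let $G=PU(r+1)$. Choose an invariant metric on the bundle $H^0(C,L_u)$ over $M$. The orthonormal bases define $\sigma$.

\begin{lemma}\label{lem_desc}
If a presentation exists, there is a unique class $[M]\in H^K_*(M)$ whose pull-back to every cover is the class of \S\ref{sec_chart}.
\end{lemma}
\pf Let $(B_0,G_0,\sigma)$ be a presentation. A tubular neighborhood of $\sigma$ is an oriented disc bundle over $M$. By the Thom isomorphism, exactly one class $[M]$ has the required pull-back to it.

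Let $(B,G)$ be another cover. Then $(B\times_\fS B_0,G\times G_0)$ is a cover. Near $\sigma$, the classes $[M]$ and $[W]$, for $W\subset\Hol(B)$, both pull back to the class of this fibre product. This neighborhood, divided by $G_0$, is a disc bundle over $W$. So pull-back from $W$ is injective, and $[M]$ pulls back to $[W]$.\epf

Add to $o=0$ the equations which cut out $\sigma$. The result is a global Kuranishi chart for $M$ with virtual class $[M]$. The chart of \cite{HS} differs only in its space of perturbations. Taking the direct sum of the two spaces shows that it has the same class.

\begin{prop}\label{prop_ax}
Let $M=\om_{g,n}(Y,\beta)$.
\begin{enumerate}
\item The Gysin pull-back of $[M]$ along a gluing map $\prod\fM_{g_v,n_v}\to\fM$ is the product of the classes of the pieces, intersected with the diagonals of $Y$ and summed over the splittings of $\beta$.
\item The class of $\om_{g,n+1}(Y,\beta)$ is the pull-back of $[M]$ to the universal curve $\pi$.
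\item For a complex vector bundle $V$ on $Y$, the index bundle $R\pi_*\ev^*V$ has Chern character $\pi_*(\mathrm{ch}(\ev^*V)\,\mathrm{Td}(T_\pi))$.
\end{enumerate}
\end{prop}
\pf (1) A presentation of $\fM$ pulls back along the gluing map. So the Gysin pull-back is the class of Lemma \ref{lem_desc} for the glued curves. Compute that class with a product of presentations of the pieces. Take $O=\bigoplus O_v$ so large that evaluation at the nodes is a fibrewise submersion. Then $\cT$ is the transverse preimage of the diagonals in $\prod\cT_v$.

(2) The universal curve $\mathfrak C\to\fM_{g,n}$ is \'etale over $\fM_{g,n+1}$, and $\om_{g,n+1}(Y,\beta)=M\times_\fM\mathfrak C$. Pull back a presentation and a space $O$ supported away from the markings. The perturbations vanish on the component that appears when the new point meets a special point. On that component the map is constant and regular. So the new $\cT$ is the universal curve over the old one.

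(3) A connection makes each $u^*V$ holomorphic. Choose orthonormal bases of the sections of $L_u$ and of $u^*V\otimes L_u^m$, for $m\gg0$. This maps a frame bundle over $M$, continuously and equivariantly, to a smooth open part of a relative Quot scheme over $B$. The formula is the pull-back of the equivariant Grothendieck-Riemann-Roch formula for the universal curve there. Compare \cite{Co} and \cite[Appendix A]{Ca}.\epf

\subsection{Localization and cutting}
For a suitable finite cover $\tilde K$ of $K$, every fixed stable map is equivariant for a unique action of $\tilde K$ on its domain. Let $\fM^K$ be the stack of curves with a $\tilde K$-action. It is smooth, and its tangent complex is the fixed part of $T\fM$. Thus $M^K$ is the space of equivariant maps over $\fM^K$. We see below that it has a presentation. Put
$$[M]^\loc=[M^K]/e(N^{\rm vir}),\qquad N^{\rm vir}=(T\fM+\ind D_u)^{\rm moving}.$$

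\begin{prop}\label{prop_cut}
\begin{enumerate}
\item After localization, $[M]$ is the push-forward of $[M]^\loc$.
\item Consider the fixed maps together with a set of nodes at which the tangent weights of the two branches have nonzero sum. Let $\Gamma$ be the graph obtained by cutting at these nodes. On this locus $[M]^\loc$ is the push-forward under gluing of
$$\frac1{|\Aut\Gamma|}\prod_v[M_v]^\loc\prod_{\rm nodes}\frac{(\ev\times \ev')^*[\text{\rm diagonal of }Y]}{-\psi-\psi'}.$$
\item Where $\tilde K$ acts trivially on the domain, $[M]^\loc$ is the virtual class of stable maps to $Y^K$ divided by $e(R\pi_*\ev^*N_{Y^K/Y})$.
\end{enumerate}
\end{prop}
\pf (1) This is the formula of \cite{H}; we identify its terms. Take a presentation of $\fM$. A fixed point of $M$ lifts along $\sigma$ to a point fixed by the graph of a homomorphism $a:\tilde K\to G$. Finitely many conjugacy classes of $a$ occur. Let $Z_a$ be the centralizer of $a$.

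Taking invariants preserves the surjectivity of $TB\to T\fM$. So the fixed locus $(B^a,Z_a)$ is a cover of $\fM^K$, and $\sigma$ restricts to a presentation. The fixed locus of the oriented orbifold $\cT/G$ is $\coprod\cT^a/Z_a$. The inclusion $\cT^a\subset\cT$ is a fibrewise smooth embedding in $\cT|_{B^a}$, followed by the base change of $B^a\subset B$. So its Euler class is that of the moving part of $T_{\cT/B}+TB$.

Now apply the Atiyah-Bott formula on $\cT/G$ to the Thom class of $O\oplus N_\sigma$, where $N_\sigma$ is the normal bundle of $\sigma$. The fixed parts give $[M^K]$. The denominator is the Euler class of the moving part of
$$(T_{\cT/B}-O)+(TB-\mathrm{Lie}\,G-N_\sigma)=\ind D_u+T\fM .$$

(2) An invariant deformation cannot smooth the chosen nodes. So gluing maps an open and closed part of $\prod\fM^K_{g_v,n_v}$ onto the stack of such curves, with degree $|\Aut \Gamma|$. An equivariant map from the glued curve is a tuple of equivariant maps which match in $Y^K$. As in Proposition \ref{prop_ax}(1), the fixed virtual class is $\prod[M_v^K]$ intersected with the diagonals of $Y^K$. By the normalization sequence,
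$$N^{\rm vir}=\sum_v N^{\rm vir}_v+\sum_{\rm nodes}(T\otimes T'-N_{Y^K/Y}),$$
where $T,T'$ are the tangent lines of the branches. Finally, the diagonal of $Y$ restricts to the diagonal of $Y^K$ times $e(N_{Y^K/Y})$.

(3) Here the equivariant maps are the maps to $Y^K$, and the fixed part of $\cT$ is a chart for them. The moving part of $D_u$ is a Cauchy-Riemann operator on $u^*N_{Y^K/Y}$.\epf

\section{Givental's formalism}\label{sec_giv}

\subsection{Genus zero}
For a ring $A$, let $\Nov(A)$ be the ring of series $\sum a_rq^r$ with $a_r\in A$ and real exponents, finitely many below any bound. Let $k$ be an algebraic closure of the fraction field of $H_T^*(pt)$. Put $\Lambda=\Nov(\C)$ and $\K=\Nov(k)$. Both fields are complete and algebraically closed. A series is \emph{small} if all its exponents are positive. A curve class $\beta$ is weighted by $q^{\omega(\beta)}$.

Let $N$ be the normal bundle of $F$. The \emph{twisted} theory of $F$ has the virtual classes of Proposition \ref{prop_cut}(3) and the pairing $\int_F\alpha\alpha'/e(N)$. Restriction identifies $H_T^*(X)\otimes k$ isometrically with $H^*(F;k)$.

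Consider an ordinary, equivariant or twisted theory. Denote its state space by $H$, its pairing by $\eta=(\ ,\ )$, and dual bases by $\phi_a,\phi^a$. Write $\lla\cdots\rra_\varepsilon$ for genus zero correlators with any number $m$ of extra insertions $\varepsilon(\psi)$, weighted by $1/m!$. Put $\la\cdots\ra=\lla\cdots\rra_0$. For small $\tau\in H$, let $\Omega^\tau_{g,n}$ be the Gromov-Witten classes on $\om_{g,n}$ with extra insertions $\tau$. Define $S_\tau$ by
$$(S_\tau(z)\alpha,\alpha')=(\alpha,\alpha')+\Big\langle\!\!\Big\langle\frac{\alpha}{z-\psi},\alpha'\Big\rangle\!\!\Big\rangle_\tau .$$
Let $[\ ]_+$ denote the part with nonnegative powers of $z$. The string, dilaton and divisor equations and the following facts are formal consequences of Proposition \ref{prop_ax}(1),(2). See \cite{G1}, \cite{G2}, \cite{KM} and \cite[Appendix 2]{CG}.
\begin{itemize}
\item[(G1)] $S_\tau^{-1}(z)=S_\tau(-z)^*$, $\ S_\tau\one=\one+\tau/z+O(z^{-2})$, and
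$$\sum\phi^a\otimes\phi^b\Big\langle\!\!\Big\langle\frac{\phi_a}{-z-\psi},\frac{\phi_b}{-z'-\psi}\Big\rangle\!\!\Big\rangle_\tau=\frac{\eta^{-1}-(S_\tau^{-1}(z)\otimes S_\tau^{-1}(z'))\eta^{-1}}{z+z'}.$$
\item[(G2)] In the twisted theory, let $\varepsilon\in H[[z]]$ be small. There is a small $\tau$ such that the vectors
$$f+\sum\phi^a\Big\langle\!\!\Big\langle\frac{\phi_a}{-z-\psi},f(\psi)\Big\rangle\!\!\Big\rangle_\varepsilon,\qquad f\in H[[z]],$$
form the space $S_\tau^{-1}H[[z]]$.
\item[(G3)] Descendant insertions $f_j(\psi_j)$, with extra insertions $\tau$, push forward on $\om_{g,n}$ to $\Omega^\tau_{g,n}$ with the insertions $[S_\tau f_j]_+(\psi_j)$.
\end{itemize}

\subsection{Quantization}\label{sec_quant}
The space $H((z))$ has the symplectic form $\mathrm{Res}\,(f(-z),f'(z))\,dz$. The total descendant and ancestor potentials $\cD$ and $\cA_\tau$ are functions of $\mathbf t(z)$, regarded as functions of $\mathbf t(z)-z\one$. A \emph{constant} is a quantity independent of $\mathbf t$, and $\propto$ means equality up to a constant factor.

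Let $a\mapsto\hat a$ be the quantization of quadratic Hamiltonians (\cite{G1}), with the sign that makes it a projective representation. We also allow $a=\partial_\lambda+a'$, where $a'$ is infinitesimally symplectic and $\partial_\lambda$ differentiates coefficients in a basis with constant pairing. For a potential $\mathcal Z$, the \emph{defect} of $a$ is $\hat a\mathcal Z/\mathcal Z$ modulo constants. We write $a\in\Ann\mathcal Z$ if the defect vanishes.

We use two facts from \cite{G1} and \cite{CGT}. The first is $\cA_\tau\propto\hat S_\tau\cD$. The second is covariance:
\begin{equation}\label{eq_cov}
a\in\Ann\mathcal Z\iff\Phi a\Phi^{-1}\in\Ann(\hat\Phi\mathcal Z).
\end{equation}
We apply \eqref{eq_cov} only when the $\psi$-classes are nilpotent and each $q$-coefficient of $a$ and $\Phi$ has a pole of finite order at $z=0$. Then the sums involved are finite in each coefficient.

For an ancestor potential $\cA$, a correlator vanishes once its $\psi$-degree exceeds $3g-3+n$. So each coefficient of the defect is a finite sum, linear in the entries of $a$. It vanishes if $a$ raises the order in $z$ by a large enough amount. Thus $\Ann\cA$ makes sense over any differential field containing the correlators. It is closed under brackets. Its elements not involving $\partial_\lambda$ form a vector space which is closed under $z$-adic limits.

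\begin{lemma}\label{lem_pole}
If $\partial_\lambda+\sum a_mz^m\in\Ann\cA$ with $a_m\in\End H$, then $a_m=0$ for $m\le-2$.
\end{lemma}
\pf Take the genus zero part of the defect which is quadratic in $\mathbf t=\sum t_jz^j$. Genus zero ancestors have at least three insertions, and those with exactly three involve only $t_0$. So the terms $(a_{-1-i-j}t_i,t_j)$ with $i+j>0$ cannot be cancelled.\epf

\subsection{The Virasoro constraints}\label{sec_virasoro}
Let $X$ have real dimension $2d$. In (S) let $\mu=(m-d)/2$ on $H^m(X)$. In (P) let $\mu=p-d/2$ on $H^{p,p'}(X)$. Put
$$l_0=z\partial_z+\tfrac12+\mu+c_1(X)/z,\qquad l_m=z^{-1}(zl_0)^{m+1}\quad(m\ge-1).$$

\begin{defn}
$X$ is \emph{Virasoro} if $l_m\in\Ann\cD^X$ for all $m\ge-1$, where $\cD^X$ is the non-equivariant potential.
\end{defn}

This is the usual condition. Indeed, let $L_m=\hat l_m$, with the usual constant added to $L_0$. These operators satisfy the Virasoro relations, so each is a multiple of a commutator of two of them. If they all act on $\cD^X$ by constants, the constants are therefore zero. In (P) the Virasoro conjecture says that every $X$ is Virasoro. In (S) the condition is a restriction: with the real grading it fails for a K3 surface.

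The condition holds for each curve class modulo torsion separately. To see this, let $\zeta$ have degree two, and type $(1,1)$ in (P). Then $\zeta/z$ commutes with $l_m$. By the divisor equation, the part of the defect of class $\beta$ is an eigenvector, with eigenvalue $\zeta\cdot\beta$, of a vector field independent of $\beta$. So the nonzero parts are linearly independent. In particular the condition is unchanged if the Novikov variables are rescaled.

\Part{Part II. Localization to the fixed locus}

\section{The localization formula}\label{sec_loc}

\subsection{Fixed maps}
Let $u:C\to X$ be a fixed stable map, with $n\geq1$ or $g\ge2$. A component of $C$ is \emph{rotating} if $\tilde T$ acts nontrivially on it. It is then a sphere with at most two special points, $u$ is nonconstant on it, and its tangent weights at these points are nonzero.

A \emph{body} is a maximal connected union of non-rotating components. With its attaching nodes as markings, a body is a stable map to $F$. Each attaching node lies on a rotating component, so Proposition \ref{prop_cut}(2) applies to it.

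At a marking on a body, $\psi$ is nilpotent. At a marking on a rotating component, $\psi$ is invertible. Hence each $q$-coefficient of the operator $S=S_0$ of the equivariant theory of $X$ is rational in $z$. We denote by $\sS$ its Laurent expansion at $z=0$.

\subsection{The formula}
Let $R(z)\in\End(H)[[z]]$ satisfy $R(-z)^*R(z)=1$, with $R-1$ small. Put
$$V(z,z')=\frac{\eta^{-1}-(R^{-1}(z)\otimes R^{-1}(z'))\eta^{-1}}{z+z'},\qquad \mathsf T(z)=z(\one-R^{-1}(z)\one).$$
For a system of classes $\Omega$, define $R.\Omega$ by the sum over stable graphs
$$(R.\Omega)_{g,n}(\alpha_1,\dots,\alpha_n)=\sum_\Gamma\frac{\mathrm{gl}_{\Gamma*}}{|\Aut\Gamma|}\prod_v\sum_{m\ge0}\frac{p_{m*}}{m!}\,\Omega_{g_v,n_v+m}(\dots,\mathsf T(\psi),\dots,\mathsf T(\psi)).$$
Here $p_m$ forgets the last $m$ points. The $j$-th leg carries $R^{-1}(\psi)\alpha_j$, and each edge carries $V(\psi,\psi')$. The sum converges because $\mathsf T$ is small.

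\begin{theorem}\label{thm_loc}
Let a torus act on $X$ as in {\rm(S)} or {\rm(P)}. There are a unique small $\tau\in H$ and a unique power series $R(z)$ such that
$$\sS=R\,S_\tau^{\tw},$$
where $S^\tw_\tau$ belongs to the twisted theory of $F$. For all stable $(g,n)$, the equivariant Gromov-Witten classes of $X$ are
$$\Omega^X_{g,n}=(R.\Omega^{\tw,\tau})_{g,n}.$$
\end{theorem}

\pf We write $S_\tau$ for $S_\tau^\tw$.

\emph{Step 1.} Let $\la\cdots\ra^\rot$ be the part of a correlator of $X$ coming from the fixed maps whose markings with $z$ or $z'$ lie on rotating components. Expand the following at $z=z'=0$:
\begin{gather*}
\varepsilon(z)=\sum\phi^a\Big\langle\frac{\phi_a}{-z-\psi}\Big\rangle^\rot,\qquad
L(z)\alpha=\alpha+\sum\phi^a\Big\langle\frac{\phi_a}{-z-\psi},\alpha\Big\rangle^\rot,\\
E(z,z')=\sum\phi^a\otimes\phi^b\Big\langle\frac{\phi_a}{-z-\psi},\frac{\phi_b}{-z'-\psi}\Big\rangle^\rot .
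\end{gather*}
A marking on a body contributes only negative powers of its variable. A marking on a rotating component contributes only nonnegative powers. By the string equation and (G1),
\begin{equation}\label{eq_three}
\varepsilon-z\one=[-z\sS^{-1}\one]_+,\qquad L=[\sS^{-1}]_+,\qquad E=[W]_{++},
\end{equation}
where $(z+z')W=\eta^{-1}-(\sS^{-1}(z)\otimes\sS^{-1}(z'))\eta^{-1}$.

\emph{Step 2.} The polar part of $\sS^{-1}\alpha$ comes from the fixed maps whose first marking lies on a body. Cut at all attaching nodes of this body. By Proposition \ref{prop_cut}, an unmarked subtree gives the insertion $\varepsilon(\psi)$ on the body. The second marking, whether on the body or on a subtree, gives $L(\psi)\alpha$. Hence
$$\sS^{-1}\alpha=L(z)\alpha+\sum\phi^a\Big\langle\!\!\Big\langle\frac{\phi_a}{-z-\psi},L(\psi)\alpha\Big\rangle\!\!\Big\rangle^\tw_\varepsilon .$$
By (G2) there is a small $\tau$ such that $S_\tau\sS^{-1}$ is a power series. It is $1$ modulo small terms, and we call it $R^{-1}$. By (G1), $R(-z)^*R(z)=1$.

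If $(\tau',R')$ is another solution, then $S_\tau S_{\tau'}^{-1}$ is both a power series and $1+O(z^{-1})$. So $S_\tau=S_{\tau'}$, and $\tau=\tau'$ by (G1).

\emph{Step 3.} Let $(g,n)$ be stable. Call a body \emph{essential} if stabilization of the domain does not contract it to a point. All rotating components are contracted. So the rest of the curve consists of genus zero trees of three kinds: those with one attaching node and no marking, those with one node and one marking, and those with two nodes and no marking. The attaching nodes lie on rotating components of these trees.

The essential bodies and the trees of the third kind form a stable graph $\Gamma$. Conversely, any such data glue to a fixed map. By Proposition \ref{prop_cut}, $\Omega^X_{g,n}$ is therefore a sum over $\Gamma$ of twisted descendant classes of $F$, pushed forward to $\prod\om_{g_v,n_v}$. The legs carry $L(\psi)\alpha_j$, the edges carry $E(\psi,\psi')$, and each vertex has any number of extra insertions $\varepsilon(\psi)$.

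\emph{Step 4.} Write $\varepsilon=\tau+(\varepsilon-\tau)$ and apply (G3) at each vertex. Since $S_\tau$ has no positive powers of $z$, we have $[S_\tau[f]_+]_+=[S_\tau f]_+$. So \eqref{eq_three} gives $[S_\tau L]_+=R^{-1}$. By (G1) we have $[S_\tau(\tau-z\one)]_+=-z\one$, and therefore
$$[S_\tau(\varepsilon-\tau)]_+=-zR^{-1}\one+z\one=\mathsf T.$$
For the edges,
$$(S_\tau(z)\otimes S_\tau(z'))W=V+\frac{(S_\tau(z)\otimes S_\tau(z'))\eta^{-1}-\eta^{-1}}{z+z'}.$$
By (G1) the last term has only negative powers of $z$ and $z'$. So the edges carry $V$, and the sum is $R.\Omega^{\tw,\tau}$.\epf

The graph sum is Givental's expansion of the operator $\hat R$ (\cite{G1}). So the equivariant ancestor potential $\cA$ of $X$ at $\tau=0$ satisfies
\begin{equation}\label{eq_pot}
\cA\propto\hat R\,\cA^\tw_\tau\propto\hat R\,\hat S_\tau^\tw\cD^\tw .
\end{equation}

\section{The grading and the shift operator}\label{sec_shift}

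From here to the end of \S\ref{sec_zero}, $T$ has rank one, with equivariant parameter $\lambda$. Put $\cO=\Nov(\C[\lambda])$. This is the Tate algebra $\Lambda\la\lambda\ra$, so it is a normal domain.

The module $H^*_T(X)$ is free over $\C[\lambda]$. Choose a homogeneous basis of it which contains $\one$ and has constant Gram matrix. To obtain one, start from any homogeneous basis, whose Gram matrix is $\eta(1+\nu)$ with $\nu$ nilpotent, and apply $(1+\nu)^{-1/2}$. Then $H_T^*(X)=H^*(X)[\lambda]$. The coefficients of $\cA$ lie in $\cO$, and at $\lambda=0$ they give the ordinary ancestor potential.

\subsection{Removing the twist}
Let $\xi=w\lambda+\rho$ run over the equivariant Chern roots of $N_i=N|_{F_i}$. Let $r_i$ be the rank of $N_i$, and let $n_i=\sum w$ be the sum of its weights. Stirling's series
$$\log\gamma(\xi)=\frac{\xi\log\xi-\xi}{z}-\frac12\log\xi+\sum_{m\ge1}\frac{B_{2m}}{2m(2m-1)}\Big(\frac z\xi\Big)^{2m-1}$$
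satisfies $\gamma(\xi+z)=\xi\gamma(\xi)$. On $F_i$ put
$$b=\sum(\xi\log(w\lambda)-w\lambda),\qquad\Delta=e^{b/z}\prod\gamma(\xi)^{-1}.$$
The logarithms of $\lambda$ cancel, so $\Delta$ is defined over $k$. It is homogeneous of degree $r_i/2$ in $z,\lambda,\rho$.

Let $\cD^F$ be the product of the ordinary potentials of the $F_i$, with each class $\beta$ given the extra weight $\prod(w\lambda)^{-\rho\cdot\beta}$. The quantum Riemann-Roch theorem states that $\cD^\tw\propto\hat\Delta\cD^F$ (\cite{CG}). Its proof uses only the three properties in Proposition \ref{prop_ax}. By \eqref{eq_pot},
\begin{equation}\label{eq_Phi}
\cA\propto\hat\Phi\,\cD^F,\qquad\Phi=\sS\Delta .
\end{equation}

Let $1_i$ be the projection to $H^*(F_i)$, and let $l_0^F$ be the direct sum of the operators $l_0$ of the $F_i$. Put $\delta=\partial_\lambda+c_1(N)/(\lambda z)$ and
\begin{gather*}
e_i=\Phi1_i\Phi^{-1}=R1_iR^{-1},\qquad x=\Phi\,zl_0^F\,\Phi^{-1},\qquad\nabla=\Phi\,\delta\,\Phi^{-1},\\
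\cG=z\partial_z+\lambda\partial_\lambda+\tfrac12+\mu+(c_1^T(X)*)/z .
\end{gather*}
Here $*$ is the small equivariant quantum product. The operators $e_i$, $x$ and $\nabla$ commute, since $1_i$, $zl_0^F$ and $\delta$ do.

\begin{lemma}\label{lem_ops}
\begin{enumerate}
\item $e_i/z$ and $\nabla$ lie in $\Ann\cA$. The component $F_i$ is Virasoro if and only if $z^{-1}x^me_i\in\Ann\cA$ for all $m\ge0$.
\item $z\nabla=z\partial_\lambda+A(z)$, where $A$ is a power series and $A(0)$ has small eigenvalues.
\item $x=z\cG-\lambda z\nabla-\lambda\sum n_ie_i$. In particular $x-z^2\partial_z$ is a power series.
\end{enumerate}
\end{lemma}
\pf The string and divisor equations say that $1_i/z$ and $\delta$ lie in $\Ann\cD^F$. So (1) follows from \eqref{eq_cov}, \eqref{eq_Phi} and \S\ref{sec_virasoro}.

Lemma \ref{lem_pole} shows that $A$ is a power series. Modulo small terms $\sS=1$, and $A(0)$ is the cup product with a nilpotent class on $F$. This gives (2).

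The dimension formula and the divisor equation give
\begin{equation}\label{eq_grad}
S^{-1}\cG S=z\partial_z+\lambda\partial_\lambda+\tfrac12+\mu+c_1^T(X)/z .
\end{equation}
In (P) we also use that the virtual classes are algebraic, so that they respect Hodge types. On $F_i$, the operator $\mu+\lambda\partial_\lambda$ restricts to $\mu_{F_i}+\lambda\partial_\lambda-r_i/2$. The class $c_1^T(X)$ restricts to $c_1(F_i)+c_1(N_i)+n_i\lambda$. By the homogeneity of $\Delta$, we get $\Phi^{-1}\cG\Phi=l_0^F+\lambda\delta+n_i\lambda/z$ on $F_i$. This is (3).\epf

\subsection{The shift operator}
For a nonzero element $y$ of a field with a derivation $\partial$, put
$$\varphi_y=y\exp\Big(\sum_{m\ge1}\frac{z^m}{(m+1)!}\,\partial^{m-1}\Big(\frac{\partial y}{y}\Big)\Big).$$
Then $\varphi_{yy'}=\varphi_y\varphi_{y'}$. Formally $\varphi_y=\exp\int_0^1e^{tz\partial}(\log y)\,dt$, so that $\varphi_ye^{z\partial}=\exp(z\partial+\log y)$.

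\begin{prop}\label{prop_shift}
There is an operator $\Sh=s(z)e^{z\partial_\lambda}$, where $s$ is an invertible element of $\End(H^*(X))\otimes\cO[[z]]$, which commutes with $\cG$ and the $e_i$. It satisfies
$$\Sh e_i=\varphi_{c_i}\exp(z\nabla)e_i,\qquad c_i=q^{h_i}\prod(w\lambda)^w,$$
for some real numbers $h_i$.
\end{prop}
\pf We follow \cite{I1}; see also \cite{Ca}. Let $Y\to\PP^1$ be the Seidel space of the action, a quotient of $\C^2\times X$. The torus $K=T\times S^1$, with parameters $\lambda,z$, acts on it. It acts on the fibre $X_0$ through $\lambda$, on the fibre $X_\infty$ through $\lambda+z$, and on $T_0\PP^1$ with weight $z$. Use the induced almost complex structure. Measure areas by the equivariant extension of $[\omega]$, which differs from a symplectic class of $Y$ by a multiple of the base class. Define
$$(\Sh\alpha,\alpha')=\sum_{\text{section classes }\beta}q^{\omega(\beta)}\la\iota_{\infty*}e^{z\partial_\lambda}\alpha,\ \iota_{0*}\alpha'\ra^Y_{0,2,\beta}.$$
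The correlators are polynomials in $\lambda$ and $z$. So $s$ has coefficients in $\cO$.

A fixed map which contributes consists of a constant section through a point of some $F_i$ and at most one tree in each of $X_0$ and $X_\infty$. The tangent weights at the two possible nodes add up to $z+t\lambda$ and $-z+t'(\lambda+z)$, with $t,t'$ rational. These are nonzero, so we may cut there.

The sections through $F_i$ have area $h_i$ and localized class $[F_i]/(z(-z)e(\chi_i))$. Here $\chi_i$ is the index along the section of the bundle with fibre $N_i$. A root of this bundle has weights $\xi$ at $0$ and $\xi+wz$ at $\infty$, and so has degree $-w$. Hence
$$e(N_i)/e(\chi_i)=\prod\gamma(\xi+wz)/\gamma(\xi).$$

The normal line of $X_0$ is trivial, with weight $z$. So a tree in $X_0$ has its localized class in $X$, divided by $z$. The diagonal of $Y$ and the insertion $\iota_{0*}\alpha'$ each give a factor $z$. The total contribution at $0$, including the case with no tree, is therefore $zS(z)^*\alpha'$. In the same way the contribution at $\infty$ is $-z\,e^{z\partial_\lambda}(S^{-1}\alpha)$. Thus
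$$\Sh=S\,\Sigma\,S^{-1},\qquad \Sigma|_{F_i}=q^{h_i}\prod\frac{\gamma(\xi+wz)}{\gamma(\xi)}\;e^{z\partial_\lambda}.$$

The Seidel space of the inverse action gives the same formula with $-w$, $-h_i$ and $e^{-z\partial_\lambda}$. That operator is $\Sh^{-1}$, so $s$ is invertible over $\cO$.

On $F_i$ the operator $\Sigma$ has degree $n_i$ and shifts $c_1^T(X)$ by $n_iz$. So it commutes with the right side of \eqref{eq_grad}, and $[\cG,\Sh]=0$. Finally $\partial_\lambda b=\log\prod(w\lambda)^w+c_1(N_i)/\lambda$, which gives
$$\Delta^{-1}\Sigma\Delta=q^{h_i}e^{-b/z}e^{z\partial_\lambda}e^{b/z}=\varphi_{c_i}\exp(z\delta).$$
Conjugation by $\Phi$ completes the proof.\epf

\Part{Part III. The non-equivariant limit}

\section{Logarithms of difference operators}\label{sec_log}

Let $\F$ be a field of characteristic zero with a derivation $\partial$. A \emph{matrix series} is an element of $\End(\F^n)[[z]]$. Let $\Sh=s(z)e^{z\partial}$, where $s$ is an invertible matrix series and the eigenvalues of $s(0)$ lie in $\F$.

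\subsection{Blocks}
\begin{lemma}\label{lem_block}
For each eigenvalue $y$ of $s(0)$ there is a unique idempotent matrix series $P_y$ which commutes with $\Sh$ and lifts the generalized eigenprojector of $y$. Every matrix series commuting with $\Sh$ commutes with $P_y$.

More generally, let $Z$ be an operator whose bracket with any matrix series is a matrix series. Suppose $[Z,\Sh]=f\Sh$, where $f$ commutes with $P_y$. Then $[Z,P_y]=0$.
\end{lemma}
\pf Take a basis adapted to the generalized eigenspaces. Conjugation by $1+z^jB$ changes the $z^j$-coefficient of $s$ by $[B,s(0)]$ and keeps the lower ones. The map $B\mapsto[B,s(0)]$ is invertible on off-diagonal blocks. So $\Sh$ can be made block diagonal, order by order. Consider then a matrix series commuting with $\Sh$. Its lowest off-diagonal coefficient commutes with $s(0)$, so it vanishes. This proves the first two assertions.

By the Jacobi identity, the matrix series $[Z,P_y]$ commutes with $\Sh$, and hence with $P_y$. It is also off-diagonal for $P_y$, since $P_y^2=P_y$. So it is zero.\epf

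On the image of $P_y$, the operator $\Sh_y=\varphi_y^{-1}\Sh$ is unipotent modulo $z$. So the series
$$D_y=\log(\Sh_y)\,P_y$$
converges $z$-adically. For $f\in\F$ we have $\Sh_y^mf=e^{mz\partial}(f)\Sh_y^m$. Modulo any power of $z$, both sides are polynomial in $m$. Differentiating at $m=0$ gives $[D_y,f]=z\,\partial f\,P_y$. Thus $D_y$ is $P_yz\partial$ plus a matrix series, whose constant term is nilpotent. The constructions of $P_y$ and $D_y$ commute with homomorphisms of differential fields.

\begin{lemma}\label{lem_log}
Let $\F$ be complete for a non-archimedean absolute value which is trivial on $\mathbb Q$, with $\partial$ continuous. Let $e$ be an idempotent matrix series commuting with $\Sh$. Suppose that on its image
$$\Sh=\varphi_c\exp D,\qquad D=z\partial+A(z),$$
where $c\in\F^\times$ and the eigenvalues $a$ of $A(0)$ satisfy $|a|<1$. Then the eigenvalues of $s(0)$ there are the $y=ce^a$, and $D=D_y+a$ on the image of $P_ye$.
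\end{lemma}
\pf The exponential converges in each coefficient of $z$, because $A(0)^m\to0$. Modulo $z$ we get $s(0)=c\exp A(0)$. The bracket $[D,\Sh]$ is a scalar series times $\Sh$. So $D$ commutes with $P_y$ by Lemma \ref{lem_block}.

On the image of $P_ye$, the operator $D-a$ is nilpotent modulo $z$. The product $U(t)=\exp(tD)\exp(-t(D-a))$ solves $U'=e^{tz\partial}(a)U$. Hence $\exp D=\varphi_{e^a}\exp(D-a)$. This says $\Sh_y=\exp(D-a)$, and we take logarithms.\epf

\subsection{Separating the blocks}
\begin{lemma}\label{lem_sep}
Let $A$ and $U$ be matrix series such that $\nabla=\partial+A(z)/z$ commutes with $x=z^2\partial_z+U(z)$. Let $E_a$ be orthogonal idempotent matrix series which commute with $x$ and lift the generalized eigenprojectors of $A(0)$. Then each $E_a$ is a $z$-adic limit of polynomials in $x$.
\end{lemma}
\pf Write $A=\sum A_jz^j$ and $U=\sum U_jz^j$. The two lowest terms of $[\nabla,x]=0$ are
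$$[A_0,U_0]=0,\qquad\partial U_0+A_0+[A_0,U_1]+[A_1,U_0]=0 .$$
Over $\overline\F$, let $\pi$ be the projector to a joint generalized eigenspace of $(U_0,A_0)$, with eigenvalues $(u,a)$. Multiply the second equation by $\pi$ and take the trace. The commutators drop out. Also $\mathrm{tr}(\partial\pi\cdot U_0)=0$, because $\partial\pi$ is off-diagonal. We get $a=-\partial u$.

So the characteristic polynomials $\chi_a$ of $U_0$ on the images of the $E_a(0)$ are pairwise coprime. The operator $\chi_a(x)E_a$ raises the order in $z$. Choose $f_m\equiv1$ modulo $\chi_a^m$, with $f_m\equiv0$ modulo $\chi_{a'}^m$ for $a'\neq a$. Then $f_m(x)\to E_a$.\epf

\section{Constraints attached to eigenvalues}\label{sec_good}

We return to the operator $\Sh$ of Proposition \ref{prop_shift}. Let $\E\subset\K$ be the splitting field of $s(0)$ over the fraction field of $\cO$. Its Galois group commutes with $\partial_\lambda$ and fixes $\Sh$, $\cG$ and $\cA$. Each eigenvalue $y$ is integral over $\cO$, and so is $y^{-1}$.

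By Lemma \ref{lem_block}, $P_y$ commutes with $z\cG$ and the $e_i$. Put
$$x_y=(z\cG-\lambda D_y)P_y .$$
The derivatives in $\lambda$ cancel. So $x_y$ is an $\E$-linear operator, defined over $\E$.

Apply Lemma \ref{lem_log} over $\K$. If $P_ye_i\ne0$, then $y=c_ie^{a_y}$ with $a_y$ small. So the lowest term of $y$ in $q$ is $c(y)=c_i$. It is a constant times $q^{h_i}\lambda^{n_i}$, and we put $n(y)=n_i$. By Lemmas \ref{lem_log} and \ref{lem_ops}(3),
\begin{equation}\label{eq_xy}
\nabla=\sum_y(D_y+a_yP_y)/z,\qquad x_y=(x+\lambda n(y)+\lambda a_y)P_y .
\end{equation}

Next apply Lemma \ref{lem_sep} with $E_a=\sum_{a_y=a}P_y$. If $P_ye_i\neq0$, then $P_ye_i=E_{a_y}e_i$. Therefore
\begin{equation}\label{eq_lim}
P_ye_i\ \text{is a $z$-adic limit of operators } f(x)e_i,\qquad f\text{ a polynomial over }\K .
\end{equation}
In particular, all the operators $z^{-1}x_y^mP_y$ are infinitesimally symplectic.

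\begin{defn}
The eigenvalue $y$ is \emph{good} if $z^{-1}x_y^mP_y\in\Ann\cA$ for all $m\ge0$.
\end{defn}

By \S\ref{sec_quant}, this is a system of identities in $\E$. It may be tested in any field containing $\E$, and \emph{every Galois conjugate of a good eigenvalue is good}.

\begin{lemma}\label{lem_good}
\begin{enumerate}
\item If $F_i$ is Virasoro whenever $P_ye_i\neq0$, then $y$ is good.
\item Let $\mathcal Y$ be a set of eigenvalues whose lowest terms $c(y)$ are distinct. If $\sum_{y\in\mathcal Y}z^{-1}x_y^mP_y\in\Ann\cA$ for all $m$, then every $y\in\mathcal Y$ is good.
\item If all eigenvalues are good, then every $F_i$ is Virasoro.
\end{enumerate}
\end{lemma}
\pf Part (1) follows from Lemma \ref{lem_ops}(1), \eqref{eq_xy} and \eqref{eq_lim}.

Since $[z^{-1},z^2\partial_z]=1$, we have
$$[e_i/z,\ z^{-1}x_y^{m+1}P_y]=(m+1)\,z^{-1}x_y^mP_ye_i .$$
Recall that $e_i/z\in\Ann\cA$. In (2), at most one $y\in\mathcal Y$ has $P_ye_i\ne0$. So $z^{-1}x_y^mP_ye_i\in\Ann\cA$ for every $y\in\mathcal Y$ and every $i$. Summing over $i$ gives (2).

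In (3), the same bracket and \eqref{eq_xy} give $z^{-1}x^mP_ye_i\in\Ann\cA$. Sum over $y$ and use Lemma \ref{lem_ops}(1).\epf

\section{The fibre at $\lambda=0$}\label{sec_zero}

\subsection{A regular logarithm}
The inclusion $\cO\subset\Lambda[[\lambda]]$ extends to an embedding of $\E$ in a field $\cP=\Lambda((\lambda^{1/\kappa}))$, for some integer $\kappa\geq1$. The embedding commutes with $\partial_\lambda$. We give $\cP$ the $\lambda$-adic absolute value. By integrality, each eigenvalue $y$ has a value $y(0)\in\Lambda^\times$.

Let $\Log:\Lambda^\times\to\Lambda$ be the homomorphism which vanishes on $\C^\times q^{\mathbb R}$ and is the logarithmic series on elements $1+\text{small}$. Put
$$\ell_y=\Log y(0)+\log\big(y/y(0)\big)\in\cP,$$
and define
\begin{equation}\label{eq_zero}
\nabla^0=\sum_y(D_y+\ell_yP_y)/z,\qquad x^0=z\cG-\lambda z\nabla^0=\sum_y(x_y-\lambda\ell_y)P_y .
\end{equation}

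\begin{lemma}\label{lem_reg}
The operators $z\nabla^0-z\partial_\lambda$ and $x^0-z^2\partial_z$ are matrices over $\Lambda[[\lambda,z]]$, and $[\nabla^0,x^0]=0$. At $\lambda=0$, the operator $x^0$ becomes $S\,zl_0\,S^{-1}$ for the ordinary theory of $X$.
\end{lemma}
\pf Let $c\in\Lambda^\times$ run over the eigenvalues of $s(0)$ at $\lambda=0$. By Hensel's lemma, their generalized eigenspaces lift to an $s(0)$-invariant splitting over $\Lambda[[\lambda]]$. The proof of Lemma \ref{lem_block} works over this ring. It gives idempotents $Q_c$ over $\Lambda[[\lambda,z]]$ which commute with $\Sh$ and $z\cG$.

Give $\lambda$ weight $1$ and $z$ weight $2$. Then $e^{z\partial_\lambda}-1$ raises the weight. So $\Sh/c-1$ is topologically nilpotent on the image of $Q_c$, and $\log(\Sh/c)$ converges there. By the argument used for $D_y$, it equals $z\partial_\lambda$ plus a matrix over $\Lambda[[\lambda,z]]$. Lemma \ref{lem_log}, applied over $\cP$, now gives
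$$z\nabla^0=\sum_c\big(\log(\Sh/c)+\Log c\big)Q_c .$$
This proves the first assertion, and shows that $z\nabla^0$ commutes with $\cG$.

It follows that $[\nabla^0,z\cG]=z\nabla^0=[\nabla^0,\lambda z\nabla^0]$. So $[\nabla^0,x^0]=0$. The last assertion follows from \eqref{eq_grad}.\epf

\subsection{The regular connection annihilates the potential}
The connections $\nabla$ and $\nabla^0$ use different branches of the logarithm. We do not know that the individual operators $P_y/z$ lie in $\Ann\cA$. So the following lemma needs an argument, and it is the reason for our choice of $\Log$.

\begin{lemma}\label{lem_flat}
$\nabla^0\in\Ann\cA$.
\end{lemma}
\pf Fix one coefficient of the defect. Let $f_*$ be its value for $\sum_yD_y/z$, and $f_y$ its value for $P_y/z$. These lie in $\E$, and $\sigma f_y=f_{\sigma y}$ for every Galois automorphism $\sigma$. Since $\nabla\in\Ann\cA$, we have
\begin{equation}\label{eq_rel}
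f_*+\sum a_yf_y=0\quad\text{in }\K .
\end{equation}
We must show that $f_*+\sum\ell_yf_y=0$ in $\cP$.

For any $c$, the sum $\sum_{c(y)=c}P_y$ is a sum of some of the $e_i$. Hence $\sum_{c(y)=c}f_y=0$. Applying $\sigma^{-1}$, we see that the vector $(f_y)$ solves the linear system
\begin{equation}\label{eq_sys}
\sum_{y:\ c(\sigma y)=c}m_y=0\qquad\text{for all }\sigma\text{ and }c .
\end{equation}
This system has integer coefficients. So $(f_y)$ is an $\E$-linear combination of integer solutions. It is therefore enough to prove the following for each integer solution $(m_y)$: there is $\theta\in\E$ which equals $\sum m_ya_y$ in $\K$ and $\sum m_y\ell_y$ in $\cP$. For then \eqref{eq_rel} becomes an identity in $\E$, and its image in $\cP$ is the one we want.

Put $1+\epsilon=\prod y^{m_y}$. By \eqref{eq_sys}, every conjugate of $1+\epsilon$ has lowest term $1$. So the minimal polynomial of $\epsilon$ has its lower coefficients in $\cO$, and they are small. Let $p$ be its degree. Then $\epsilon^m=\sum_{j<p}o_{mj}\epsilon^j$, where $o_{mj}\in\cO$ tends to $0$ as $m\to\infty$. Define
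$$\theta=\sum_{j<p}\Big(\sum_{m\geq1}\frac{(-1)^{m-1}}{m}o_{mj}\Big)\epsilon^j\in\cO[\epsilon].$$
In $\K$ we have $\theta=\log(1+\epsilon)=\sum m_ya_y$. In particular $\partial_\lambda\theta=\sum m_y\partial_\lambda y/y$ holds in $\E$. So $\theta$ and $\sum m_y\ell_y$ have the same derivative in $\cP$.

Evaluation at $\lambda=0$ is continuous on $\cO$. Hence $\epsilon(0)$ is small, and
$$\theta(0)=\log(1+\epsilon(0))=\sum m_y\Log y(0).$$
So the two elements also have the same value at $\lambda=0$, and they are equal.\epf

\begin{prop}\label{prop_zero}
$X$ is Virasoro if and only if all eigenvalues are good.
\end{prop}
\pf Put $v_m=z^{-1}(x^0)^m$. By Lemma \ref{lem_reg}, its defect has coefficients in $\Lambda[[\lambda]]$. By \eqref{eq_cov}, $X$ is Virasoro if and only if all these defects vanish at $\lambda=0$.

If all eigenvalues are good, then $v_m\in\Ann\cA$ by \eqref{eq_zero}. So $X$ is Virasoro.

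Conversely, let $X$ be Virasoro, and put $f=\hat v_m\cA/\cA$. Since $\nabla^0$ commutes with $v_m$, their quantizations commute up to a constant. Apply this relation to $\cA$ and use Lemma \ref{lem_flat}. We get
$$\partial_\lambda f+\mathcal Lf=\text{constant}.$$
Here $\mathcal L$ is a differential operator in $\mathbf t$, with coefficients in $\Lambda[[\lambda]]$, which kills constants. If $f$ is constant modulo $\lambda^j$, then so is $\partial_\lambda f$, and therefore $f$ is constant modulo $\lambda^{j+1}$. The case $j=1$ is our hypothesis. So $v_m\in\Ann\cA$ for all $m$.

Apply Lemma \ref{lem_sep} to $\nabla^0$ and $x^0$, with $E_\ell=\sum_{\ell_y=\ell}P_y$. It gives
$$\sum_{\ell_y=\ell}z^{-1}x_y^mP_y=z^{-1}(x^0+\lambda\ell)^mE_\ell\in\Ann\cA .$$
The left side is defined over $\E$, so this also holds over $\K$. If $\ell_y=\ell_{y'}$, then $y/y'$ lies in $\Lambda^\times$ and in the kernel $\C^\times q^{\mathbb R}$ of $\Log$. So distinct eigenvalues in the sum have distinct lowest terms. By Lemma \ref{lem_good}(2), all eigenvalues are good.\epf

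\Part{Part IV. The Virasoro constraints}

\section{Localization of the Virasoro constraints}

\begin{theorem}\label{thm_iff}
Let a torus act on $X$ as in {\rm(S)} or {\rm(P)}. Then $X$ is Virasoro if and only if every component of the fixed locus is Virasoro.
\end{theorem}
\pf A generic rank one subtorus has the same fixed locus. For its action, both conditions are equivalent to all eigenvalues being good, by Lemma \ref{lem_good} and Proposition \ref{prop_zero}.\epf

\begin{theorem}\label{thm_half}
Let $T$ have rank one, and let $n_i$ be the sum of the normal weights at $F_i$. Suppose that every $F_i$ with $n_i\ge0$ is Virasoro. Then all the $F_i$ are Virasoro, and so is $X$. The same holds with $n_i\le0$ in place of $n_i\ge0$.
\end{theorem}
\pf By Lemma \ref{lem_good}(1), every eigenvalue with $n(y)\ge0$ is good. Let $y$ be any eigenvalue. Since $y^{\pm1}$ are integral and $\cO$ is normal, the product of the conjugates $y'$ of $y$ is a unit of $\cO$. The lowest $q$-coefficient of a unit of $\cO$ is a unit of $\C[\lambda]$. Hence
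$$\sum_{y'}n(y')=0 .$$
So some conjugate has $n(y')\ge0$ and is good. Therefore $y$ is good. Now apply Lemma \ref{lem_good}(3) and Proposition \ref{prop_zero}. For the last statement, invert the action.\epf

\section{Applications}

\subsection{Small fixed loci}
A point is Virasoro by Kontsevich's theorem (\cite{K2}). In (P), every curve is Virasoro by Okounkov-Pandharipande (\cite{OP}). So Theorem \ref{thm_iff} gives the following.

\begin{corollary}
A closed symplectic manifold which has a Hamiltonian torus action with isolated fixed points is Virasoro. So is a smooth projective variety which has a torus action with fixed locus of dimension at most one.
\end{corollary}

This covers smooth projective spherical varieties, Hilbert schemes of points on projective toric surfaces, and Tolman's manifold (\cite{To}). No semisimplicity of the ordinary quantum cohomology is needed. For $G/P$ the conclusion also follows from Teleman's theorem (\cite{Te}) and the semisimplicity proved recently in \cite{LLYZ}.

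\subsection{Projective bundles, blow-ups and quotients}
\begin{corollary}\label{cor_blow}
The following hold for closed symplectic manifolds and for smooth projective varieties.
\begin{enumerate}
\item A projective bundle $\PP(V)\to B$ is Virasoro if and only if $B$ is.
\item Let $Z\subset X$ be a connected submanifold of complex codimension $r\ge2$. The blow-up $\mathrm{Bl}_ZX$ is Virasoro if and only if $X$ and $Z$ both are.
\end{enumerate}
\end{corollary}
\pf (1) Scale the last summand of $\PP(V\oplus\C)$. The fixed components are $\PP(V)$ and $B$, with weight sums $1$ and $-\mathrm{rank}\,V$. Apply Theorem \ref{thm_half} with both signs.

(2) As in \cite{I2}, blow up $X\times\PP^1$ along $Z\times\{0\}$ and rotate $\PP^1$. The fixed components are $\mathrm{Bl}_ZX$, $X$ and $Z$, with weight sums $1$, $-1$ and $1-r$. Apply Theorem \ref{thm_half} with both signs.\epf

\begin{corollary}
Among smooth projective threefolds, being Virasoro is a birational invariant. In particular, every smooth projective rational threefold is Virasoro.
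\end{corollary}
\pf By weak factorization (\cite{AKMW}), two birational smooth projective threefolds are connected by blow-ups and blow-downs of smooth projective threefolds along points and smooth curves. These centres are Virasoro, and so is $\PP^3$.\epf

\begin{corollary}
In {\rm(S)}, let a circle act freely on a level set of its moment map. If $X$ is Virasoro, then so is the symplectic quotient.
\end{corollary}
\pf By Theorem \ref{thm_iff}, all the $F_i$ are Virasoro. The fixed components of a symplectic cut at this level are some of the $F_i$, together with the quotient. The weight sum of the quotient is $\pm1$. Apply Theorem \ref{thm_half} with the opposite sign.\epf

\begin{remark}
Our definition separates curve classes only modulo torsion. To separate integral classes, give $\beta$ the extra weight $\chi(\beta)$, where $\chi$ is a character of $H_2(X;\mathbb Z)$. This group injects into $H_2^T(X;\mathbb Z)$, because every loop can be pushed into the minimum of the moment map. So $\chi$ extends to the section classes of Proposition \ref{prop_shift}. The only change in the proofs is a nonzero complex factor in each $c_i$.

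Hence, if the hypotheses hold for every integral class, so do the conclusions about $X$, and about any $F_j$ for which $H_2(F_j;\mathbb Z)\to H_2(X;\mathbb Z)$ is injective. This applies to $\PP(V)$ and $\mathrm{Bl}_ZX$ in Corollary \ref{cor_blow}. In particular it recovers the main theorem of \cite{OA}.
\end{remark}

\end{document}
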